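\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TC}{\mathcal{TC}}
\newcommand{\claim}[2]{\begin{quote}\emph{(#1) #2}\end{quote}}

\begin{document}

\title{The class of claw-free graphs: decomposition, reduction to
edge-coloring, and coloring with $\chi+1$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is \emph{claw-free} if it has no induced $K_{1,3}$. We give a
randomized polynomial-time algorithm that colors every claw-free graph $G$
with at most $\chi(G)+1$ colors. The error of one cannot be removed unless
NP${}={}$RP. The algorithm rests on a decomposition theorem, which we use to
reduce the coloring of claw-free graphs to the edge-coloring of multigraphs
without losing any colors. The same reduction yields optimal colorings, in
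randomized polynomial time, of claw-free graphs whose holes have bounded
length, and in particular of $(K_{1,3},P_t)$-free graphs for every fixed $t$.
\end{abstract}

\section{Introduction}

Graphs are finite and simple throughout, although multigraphs may have
parallel edges. The \emph{claw} is $K_{1,3}$, and a graph is
\emph{$(H_1,\dots,H_r)$-free} if none of $H_1,\dots,H_r$ occurs in it as an
induced subgraph. We write $\chi$, $\omega$, $\alpha$ and $\Delta$ for the
chromatic number, clique number, stability number and maximum degree, and $n$
for the number of vertices. A \emph{hole} is an induced cycle of length at
least four.

Line graphs are claw-free. Coloring them optimally is NP-hard~\cite{Holyer},
but Vizing's theorem colors them in polynomial time with $\chi+1$ colors. For
line graphs of multigraphs, the same guarantee follows from the
Goldberg--Seymour conjecture, which was proved in~\cite{CJZ} and has an
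algorithmic proof~\cite{CHYZ}. We extend this guarantee to all claw-free
graphs.

\begin{theorem}\label{main}
There is a randomized polynomial-time algorithm that, given a claw-free graph
$G$, returns a proper coloring which, with probability at least $1-2^{-n}$,
uses at most $\chi(G)+1$ colors.
\end{theorem}

\begin{theorem}\label{holes}
For every fixed $\ell$, there is a randomized polynomial-time algorithm that,
given a claw-free graph with no hole longer than $\ell$, returns a proper
coloring which is optimal with probability at least $1-2^{-n}$.
\end{theorem}

Both follow from a reduction to edge-coloring (Theorem~\ref{reduction}).
Randomness enters only through the Exact Matching problem, for which no
deterministic polynomial-time algorithm is known (see~\cite{Goel}). The
exponents in our running times are very large, and we do not optimize them.

Chudnovsky and Seymour~\cite{CS6} proved that $\chi\le2\omega$ for connected
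claw-free graphs with $\alpha\ge3$. King and Reed~\cite{KR} showed how to
color claw-free graphs with $\lceil(\Delta+1+\omega)/2\rceil$ colors. For the
subclass of quasi-line graphs, they proved that $\chi$ is asymptotic to the
fractional chromatic number $\chi_f$~\cite{KRasy}.

Exact coloring has been studied for subclasses defined by further forbidden
subgraphs. Lozin and Malyshev~\cite{LM} left open the case of
$(K_{1,3},4K_1)$-free graphs. Preissmann, Robin and Trotignon~\cite{PRT} and
Robin and Robinson~\cite{RR} solved subcases of it, using small sets that meet
all stable triples. Theorem~\ref{holes} covers this class, as well as
$(K_{1,3},P_t)$-free graphs for every $t$.

We rely on the structure theory of Chudnovsky and Seymour~\cite{CS1,CS5} and
on the skeletal graphs of~\cite{KR}. Replacing strips by small line graphs is
familiar from the stable set problem~\cite{FOS}. We also borrow the rounding
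of prefix sums from~\cite{BOR}, and the device of fixing one choice at a time
from Rado's proof of Hall's theorem.

\section{Terminology and notation}

A vertex is \emph{complete} (\emph{anticomplete}) to a set if it is adjacent
to all (none) of its members, and is \emph{mixed} on the set otherwise.
Vertices are \emph{twins} if they have the same closed neighborhood in $G$.
We use the same word when working in the complement $\overline G$, where twins
are nonadjacent. A \emph{triad} is a stable set of size three. A
\emph{$1$-join} is a partition of $V(G)$ into two nonempty sets such that the
ends of the edges between them form a (possibly empty) clique.

Disjoint nonempty cliques $U,V$ form a \emph{homogeneous pair} if no other
vertex is mixed on $U$ or on $V$. The pair is \emph{skeletal} if deleting any
edge between $U$ and $V$ decreases $\omega(G[U\cup V])$. In that case these
edges lie in one clique, and $U\cup V$ meets at most four twin classes. A
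graph is \emph{skeletal} if all its homogeneous pairs are.

\begin{theorem}[{\cite[Theorem 2.1]{KR}}]\label{skeletal}
In polynomial time, by repeatedly deleting edges between the two cliques of a
nonskeletal homogeneous pair, one can turn a claw-free graph $G$ into a
skeletal claw-free graph $G'$. Every $q$-coloring of $G'$ yields a
$q$-coloring of $G$ in polynomial time.
\end{theorem}

In a \emph{trigraph}, each pair of vertices is strongly adjacent,
semiadjacent or strongly antiadjacent, and the semiadjacent pairs form a
matching. A \emph{thickening} replaces each vertex by a nonempty clique. Two
such cliques are complete to each other in the first case, anticomplete in the
third, and neither in the second.

A \emph{circular (linear) interval graph} has its vertices on a circle (line),
two being adjacent when they lie in a common member of a given family of
intervals. Fix a sufficiently large absolute constant $c_0$. A graph is
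\emph{easy} if it is a circular interval graph or has clique-width at most
$c_0$. Easy graphs can be colored optimally in polynomial
time~\cite{DHH,SH,OS,KoRo}.\footnote{The algorithm of~\cite{OS} may also
accept graphs of larger, but still bounded, clique-width. This does no harm.}
Circular interval graphs satisfy $\chi=\lceil\chi_f\rceil$~\cite{NK}.

We use two routine facts about thickenings in which all semiadjacent pairs
become skeletal. First, linear and circular interval trigraphs give linear and
circular interval graphs: order each pair by inclusion of neighborhoods.
Second, suppose that the trigraph splits into cells of bounded size, that each
semiadjacent pair lies in a cell, and that adjacency between cells depends
only on boundedly many vertex labels. Then the thickening has bounded
clique-width. We call such trigraphs \emph{cellular}.

A \emph{fractional matching} assigns nonnegative masses to edges. It is
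\emph{perfect} if each vertex receives total mass one. A \emph{packing} is a
set of disjoint triangles.

\section{A decomposition theorem for claw-free graphs}

Here is the main result of this section. The terms in (d) and (e) are defined
immediately after it.

\begin{theorem}\label{decomp}
Let $k\ge1$, and let $G$ be a skeletal claw-free graph with no $1$-join. Then
one of the following holds, and a certificate for one of them can be found in
polynomial time:
\begin{enumerate}[(a)]
\item $G$ is the line graph of a multigraph;
\item $G$ is easy;
\item $\alpha(G)\le3$, and at most ten twin classes together meet every triad;
\item $G$ has a $k$-reducible strip;
\item $\alpha(G)=3$, and $\overline G$ can be trimmed to a necklace.
\end{enumerate}
\end{theorem}

A \emph{strip} is a triple $(J,K,K')$, where $K,K'$ are cliques and $G[J]$ is
connected, such that:
\begin{itemize}
\item $X=J\cap K$, $Y=J\cap K'$ and the \emph{interior} $J\setminus(X\cup Y)$
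are nonempty and pairwise disjoint;
\item every edge with exactly one end in $J$ lies in $K$ or in $K'$;
\item every vertex of $K\cap K'$ has all its neighbors in $K\cup K'$.
\end{itemize}
Let $a=|X|$ and $b=|Y|$. The \emph{overlap} of a coloring of $G[J]$ is the
number of colors used on both $X$ and $Y$. For
$\max(0,a+b-k)\le j\le\min(a,b)$, the \emph{test graph} $G_j$ is obtained from
$G[J]$ by adding a clique of $k-j$ vertices. Of these, $b-j$ are joined to
$X$, $a-j$ to $Y$, and $k-a-b+j$ to $X\cup Y$. Then $G_j$ is $k$-colorable if
and only if $G[J]$ has a $k$-coloring of overlap $j$. The strip is
\emph{$k$-reducible} if its test graphs are easy and the overlaps of the
$k$-colorings of $G[J]$ form a (possibly empty) interval of integers.

Now let $H$ be the complement of a connected claw-free graph with $\alpha=3$.
Thus $H$ is $K_4$-free, and every triangle of $H$ is dominating. A vertex is a
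\emph{core} vertex if it lies in a triangle of $H$.

Let $U,V$ be a homogeneous pair of $\overline H$ such that every triangle
meeting $U\cup V$ meets both. To \emph{trim} $H$ is to delete all edges between
$U$ and $V$ except those of a maximum matching. This preserves the stated
properties of $H$. It also preserves the minimum size of a partition into
cliques, as we may permute $U$ and $V$.

Consider nonempty stable sets $S_j$ ($j\in\mathbb Z_{3m}$) of $H$, called
\emph{sites}. \emph{Block} $i\in\mathbb Z_m$ has sites $S_i,S_{i+m},S_{i+2m}$,
and its triangles are those that meet all three. Let $\dist$ denote cyclic
distance in $\mathbb Z_{3m}$. We call $H$ a \emph{necklace} if the following
hold.
\begin{enumerate}[(N1)]
\item Every triangle belongs to exactly one block, and every vertex in a site
of a block lies in a triangle of that block. Two sites are equal or disjoint.
The indices of equal sites form a run of at most three, and two blocks share
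at most one site.
\item Each block is a bead, a link, a fan, or half of a double link.
\begin{itemize}
\item A \emph{bead} shares no site. It has clique-width at most $c_0$ or is
\emph{monotone}. The latter means that its sites can be ordered so that,
whenever $u\in S_j$ is adjacent to $v\in S_{j+m}$, every $u'\le u$ is adjacent
to every $v'\ge v$.
\item In a \emph{link}, all three sites are twin classes.
\item In a \emph{fan}, one site is a twin class. The other two, its
\emph{blades}, are not shared, and the edges between them form a perfect
matching.
\item A \emph{double link} is a pair of consecutive blocks with sites
\[P=S_j,\quad X=S_{j+m}=S_{j+m+1},\quad M=S_{j+2m},\quad M'=S_{j+1},\quad
P'=S_{j+2m+1}.\]
Here $P,P'$ are twin classes, and $X,M,M'$ lie in no other block. The last
three split into twin classes $X_q,M_q,M'_q$. The triangles are those meeting
$P,M_q,X_q$ or $X_q,M'_q,P'$ for some $q$, and every edge within either block
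lies in a triangle. Moreover, $M_q$ is anticomplete to $M'_q$ and complete to
$M'\setminus M'_q$, and the common neighbors of $M_q$ and $M'_q$ are exactly
the vertices of $X_q$.
\end{itemize}
The twin-class sites named above are called \emph{hubs}.
\item Let $T,T'$ be triangles of different blocks. If a vertex of $T$ equals,
or is a twin of, a vertex of $T'$, then there is no edge between the remaining
vertices of $T$ and those of $T'$. Otherwise, the vertex of $T$ in its site
$S_j$ and the vertex of $T'$ in its site $S_l$ are adjacent exactly when
$\dist(j,l)>m$.
\item For each non-core vertex $w$ there is a $j$ such that $w$ is complete to
$S_{j+1},\dots,S_{j+m-1}$ and anticomplete to $S_{j+m+1},\dots,S_{j+3m-1}$. If
$w$ is mixed on $S_j$ or on $S_{j+m}$, then these are the blades of a fan.
\end{enumerate}

Two consequences will be used often. No core vertex outside a fan's blades is
mixed on a blade. A vertex outside the blades with a neighbor in them has a
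neighbor in every edge between them.

\subsection{Strips}

We use the following theorem in its form for graphs. The classes
$\mathcal Z_i$ are those of~\cite{CS5}.

\begin{theorem}[{\cite[7.2]{CS5}}]\label{global}
Let $G$ be a connected claw-free graph whose vertex set is not a union of
three cliques. Then either $G$ is a thickening of an icosahedral, long
circular interval or antiprismatic trigraph, or the following holds. There are
a partition of $V(G)$ into at least two parts and a family of cliques such
that:
\begin{itemize}
\item every edge between different parts lies in a clique of the family;
\item every part meets one or two of these cliques;
\item if a part $J$ meets two of them, in $X$ and $Y$, then either $|J|=1$, or
$X\cap Y=\emptyset$ and $(G[J],X,Y)$ is a thickened member of
$\mathcal Z_1\cup\dots\cup\mathcal Z_5$ with its two end vertices deleted,
where $X,Y$ are the neighborhoods of those ends.
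\end{itemize}
\end{theorem}

Icosahedral trigraphs have at most twelve vertices. Members of $\mathcal Z_1$
are linear interval trigraphs with $X,Y$ at the two ends. Members of
$\mathcal Z_2,\dots,\mathcal Z_5$ are cellular, and for
$\mathcal Z_2,\mathcal Z_3,\mathcal Z_4$ the interior is a clique.

The class $\mathcal Z_5$ gives \emph{gears}. A gear is a union of (possibly
empty) cliques $X_1,X_2,Y_1,Y_2,U,V$ and $Z_{rs}$ ($r,s\in\{1,2\}$), with
$X=X_1\cup X_2$ and $Y=Y_1\cup Y_2$. These cliques are pairwise complete, with
the following exceptions: $X$ is anticomplete to $Y\cup U$; $Y$ is
anticomplete to $V$; $Z_{rs}$ is anticomplete to
$X_r\cup Y_s\cup Z_{3-r,3-s}$; and adjacency between $U$ and $V$ is arbitrary.

\begin{lemma}\label{interval}
Suppose that $G[J]$ is a linear interval graph with $X,Y$ at its ends, or is
claw-free with interior a clique, or is a gear. Then the overlaps of its
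$k$-colorings form an interval.
\end{lemma}
\begin{proof}
In the first case the test graphs are circular interval graphs. The sizes of
the three added twin classes are affine in $j$, so $\chi_f(G_j)$ is convex in
$j$. The result follows from $\chi=\lceil\chi_f\rceil$.

In the other cases, take $k$-colorings $f,f'$ of overlaps $j>j'$. We produce
overlap $j-1$. A color class is \emph{inner} if it misses $X\cup Y$, and
\emph{shared} if it meets both $X$ and $Y$. Then $f$ has $q=k-a-b+j$ inner
classes, counting empty ones, and $f'$ has $q'<q$. We may assume that no
coloring of overlap $j$ has an empty class, since otherwise we split a shared
class.

Suppose that the interior is a clique, and let $\{c\}$ be an inner class of
$f$. If $c$ has a nonneighbor in $X\cup Y$ in a shared class, move that
nonneighbor to the class of $c$. Otherwise, as there is no claw, no shared
class meets the interior. So $f$ matches, by nonedges, all but $q$ interior
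vertices to $X\cup Y$, and $f'$ gives a larger such matching. Augment the
former, and recolor along the augmenting path. One new vertex of $X\cup Y$
becomes matched. If it was in a shared class, the overlap drops by one.
Otherwise a color is freed, and we split a shared class.

Now consider a gear. A class that is not inner contains at most one interior
vertex. For a set $T$ of interior vertices, let $t_{rs},t_U,t_V$ count its
members in $Z_{rs},U,V$, and put
\[\delta_X=\sum_r(t_{r1}+t_{r2}-|X_r|)^+,\qquad
\delta_Y=\sum_s(t_{1s}+t_{2s}-|Y_s|)^+.\]

\claim{1}{$X\cup Y\cup T$ has an $(a+b-j)$-coloring of overlap $j$ if and only
if (i) $t_{rs}\le|X_r|+|Y_s|$ for all $r,s$; (ii) $\delta_X+t_V\le b-j$ and
$\delta_Y+t_U\le a-j$; and (iii) $|T|\le a+b-j$.}
\begin{proof}[Proof of (1)]
The vertices of $V$, and the excess vertices counted by $\delta_X$, must go to
classes that miss $X$. The same holds with $U,\delta_Y,Y$. This gives
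necessity. Conversely, by Hall's theorem the excess vertices can be chosen
disjointly if $\sum_{R\times S}t_{rs}\le\sum_R|X_r|+\sum_S|Y_s|$ for all
$R,S\subseteq\{1,2\}$, and this follows from (i)--(iii). Place them, and
$T\cap(U\cup V)$, in the appropriate unshared classes. Place the rest of $T$
arbitrarily, one vertex per class, and then distribute $X$ and $Y$. This
proves (1).
\end{proof}

Choose $f$ with as many two-vertex inner classes as possible, and let $T$ be
the set of interior vertices outside its inner classes. It suffices to add an
inner class to $T$ so that (i) holds and (iii) holds for $j-1$. Indeed, (ii)
then holds for $j-1$: each left side grows by at most one, unless both terms
of $\delta_X$ (or $\delta_Y$) grow, in which case (iii) implies the
inequality.

Each inner class lies in one of the \emph{families} $Z_{11}\cup Z_{22}$,
$Z_{12}\cup Z_{21}$, $U\cup V$. Call $Z_{rs}$ \emph{full} if equality holds in
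(i). We may assume that every one-vertex inner class lies in a full $Z_{rs}$,
for otherwise it can be added to $T$. By the choice of $f$, all of
$Z_{3-r,3-s}$ is then in two-vertex inner classes. In such a family, $f$ has
the fewest possible inner classes and the most possible two-vertex inner
classes. In all other families, the inner classes of $f$ have two vertices.

As $q'<q$, the coloring $f'$ has fewer inner classes than $f$ in these other
families. Hence some inner class $Q$ of $f$ meets no full set. Also $p'<p$,
where $p,p'$ count the two-vertex inner classes of $f,f'$. The interior has
exactly $|T|+q+p$ vertices, and at most $k+p'$. Thus $|T|\le a+b-j-1$, and we
may add $Q$ to $T$.
\end{proof}

\begin{lemma}\label{stripcase}
In Theorem~\ref{decomp}, if $G$ has the partition described in
Theorem~\ref{global}, then (a), (b) or (d) holds. In the last case, a
$k$-reducible strip can be found in polynomial time.
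\end{lemma}
\begin{proof}
A part meeting only one clique would give a $1$-join. Suppose that no part has
nonempty interior. Then each part is a vertex or a skeletal homogeneous pair.
So the edges of $G$ are covered by cliques, at most two through each vertex,
and (a) holds.

Otherwise, let $J$ have nonempty interior, and let $K,K'$ be its cliques. The
vertices of $K\cap K'$ are one-vertex parts. Suppose that
$K\setminus J\subseteq K'$. Then all edges leaving $J\cup K$ lie in $K'$, so
$V(G)=J\cup K$. Thus $G$ is $G[J]$ with a clique joined to $X\cup Y$, and (b)
holds. By symmetry we may assume that there are $x'\in K\setminus(J\cup K')$
and $y'\in K'\setminus(J\cup K)$. Then $K=N[x]\cap N[x']$ for any $x\in X$,
and similarly for $K'$.

Delete the edges of $K$ and $K'$, and let $J_0\subseteq J$ be a component
containing an interior vertex. It meets both $K$ and $K'$, as $G$ has no
$1$-join. So $(J_0,K,K')$ is a strip. Its test graphs are easy, and it is
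$k$-reducible by Lemma~\ref{interval}. There are $O(n^5)$ candidates of this
form, and each can be tested by coloring its test graphs.
\end{proof}

\subsection{Necklaces}

In this subsection, adjacency refers to $H=\overline G$, except when we speak
of trigraphs.

A graph is \emph{prismatic} if every vertex outside a triangle has exactly one
neighbor in it. The pairs of an antiprismatic trigraph that are not strongly
adjacent form a prismatic graph $H_0$. A semiadjacent pair either has both
ends outside the core of $H_0$, or lies in a triangle which is the only one
containing either end.

Let $(V_0,V_1,V_2)$ be a $3$-coloring of $H$, with indices modulo three. A
\emph{worn chain} is an ordered partition of $V(H)$ into \emph{terms} with the
following property. For $u\in V_r$ and $v\in V_{r+1}$ in different terms, $uv$
is an edge only if the term of $u$ comes first, and in that case it is an edge
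unless both $u,v$ are non-core.

\begin{theorem}[{\cite[4.1]{CS5}}]\label{hex}
Every $3$-colored complement of a claw-free graph has a worn chain in which
the complement of each term is, up to permuting colors, a thickening of a
member of one of the classes $\TC_1,\dots,\TC_5$.
\end{theorem}

These classes consist of certain line trigraphs, long circular interval
trigraphs, near-antiprismatic trigraphs, antiprismatic trigraphs, and sporadic
trigraphs on at most nine vertices, respectively. Members of
$\TC_1,\TC_3,\TC_5$ are cellular. Except in $\TC_4$, every vertex lies in a
triad.

\begin{theorem}[{\cite[11.1, 11.2]{CS1}, \cite[Lemma 3.1]{PRT}}]\label{prism}
Every $3$-colored prismatic graph has a worn chain whose terms are
triangle-free, isomorphic to $L(K_{3,3})$, or canonically colored path of
triangles graphs. Every prismatic graph that is not $3$-colorable is a cycle
of triangles graph or has at most ten vertices meeting all triangles.
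\end{theorem}

The full definitions of path and cycle of triangles graphs are in~\cite{CS1}
and are reproduced in~\cite{RR}. We recall their shape. There is a partition
into stable sets $X_j$, with $1\le j\le2s+1$ for a path. For a cycle,
$j\in\mathbb Z_{2s}$ with $s\ge5$ and $s\equiv2\pmod3$. The canonical coloring
is by $j$ modulo three.
\begin{itemize}
\item Each $X_{2i}$ has a nonempty subset $\hat X_{2i}$, and the non-core
vertices are those of the sets $X_{2i}\setminus\hat X_{2i}$. Of two
consecutive sets $\hat X_{2i}$, at least one is a singleton, and so are the
first and last in a path.
\item Nonconsecutive sets $X_j,X_l$ ($j<l$) are anticomplete if
$l-j\not\equiv2\pmod3$. Otherwise they are complete, except for pairs of
non-core vertices and for the case of odd $j$ and $l=j+2$.
\item Each odd set splits into $L_j,M_j,R_j$. Each triangle consists either of
a singleton $\hat X_{2i}$ and an edge of a perfect matching between $R_{2i-1}$
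and $L_{2i+1}$, or of a vertex of $M_{2i+1}$ and its unique neighbors in
$\hat X_{2i}$ and $\hat X_{2i+2}$.
\item If $|\hat X_{2i}|>1$, then it is matched to both $M_{2i-1}$ and
$M_{2i+1}$. Vertices of these two sets are nonadjacent exactly when they have
the same neighbor in $\hat X_{2i}$.
\item A non-core vertex of $X_{2i}$ is anticomplete to
$M_{2i-1}\cup M_{2i+1}\cup L_{2i-1}\cup R_{2i+1}$, and is adjacent to one end
of each edge between $R_{2i-1}$ and $L_{2i+1}$.
\end{itemize}

\begin{lemma}\label{pathcycle}
If $G$ is a thickening of an antiprismatic trigraph whose graph $H_0$ is a
path or cycle of triangles graph, then $H$ can be trimmed to a necklace in
polynomial time.
\end{lemma}
\begin{proof}
If $H_0$ has just one triangle, trim to a fan whose hub comes from a vertex in
no semiadjacent pair. Otherwise every vertex of every $\hat X_{2i}$ lies in at
least two triangles. So the only semiadjacent pairs in the core are edges
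between $R_{2i-1}$ and $L_{2i+1}$.

Trim at all edges between these sets, whether semiadjacent or not. The
triangles of the first kind at $\hat X_{2i}$ then form a fan. Those of the
second kind form links, and double links centered at the sets $\hat X_{2i}$ of
size greater than one. List the blocks in their natural order. Place the
residues of $-j$ modulo three on the three thirds of $\mathbb Z_{3m}$. For a
cycle this closes up because $2s\equiv1\pmod3$.

Axioms (N1)--(N4) now follow from the list above and the prismatic property.
For (N4), note that a vertex left unmatched by trimming is complete to the hub
of its fan. In the blocks not containing that hub it has the same neighbors as
its blade, so its neighborhood in the core is a run of $m$ sites.

To find this structure, let $Y_i$ be the set arising from $\hat X_{2i}$. We
guess two hubs: the first and last for a path, and two successive ones for a
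cycle. In a cycle, if a set $Y_i$ lies between these two, it is read off from
the triangles. Each further $Y_{i+1}$ consists of the new vertices that lie
both in a triangle meeting $Y_i$ and in a triangle missing $Y_i$. The sets
$Y_i$ determine the blocks, and the axioms can then be checked.
\end{proof}

\begin{lemma}\label{threecliqued}
If $G$ is connected, skeletal and claw-free, $\alpha(G)=3$, and $H$ is
$3$-colorable, then $H$ can be trimmed to a necklace in polynomial time.
\end{lemma}
\begin{proof}
Color a triangle. Since it is dominating, a $3$-coloring of $H$ can be found
by $2$-SAT. For $u\in V_r$ and $v\in V_{r+1}$, draw an arc $u\to v$ if they
are adjacent. Draw $v\to u$ if they are nonadjacent and not both non-core. The
strong components, in topological order, form a worn chain whose terms have no
nontrivial worn chain. So each term is as in Theorem~\ref{hex}.

Consider a term arising from $\TC_4$. A worn chain of $H_0$ lifts to one of
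the term. By Theorem~\ref{prism}, the term is therefore triangle-free, or
arises from $L(K_{3,3})$ and is a bead, or is covered by
Lemma~\ref{pathcycle}.

Consider a term arising from another class, and suppose that it has a non-core
vertex $w$. Then $w$ arises from a vertex $u$ all of whose triads contain the
vertex $v$ semiadjacent to $u$. We go through the definitions in~\cite{CS5}.
\begin{itemize}
\item In $\TC_1$ there is no such $u$.
\item In $\TC_2$, cut the clique containing $u$ next to $u$, and cut the other
two cliques at the boundary of the set of strong antineighbors of $u$. This
gives a nontrivial worn chain, unless those antineighbors form one of the
three cliques.
\item In $\TC_3$ and $\TC_5$, the strong antineighbors of $u$ form one of the
three cliques, with one exception. In the nine-vertex sporadic family, $u$ may
be $v_1$ or, symmetrically, $v_8$. Merging $v_5,v_6$ (respectively $v_3,v_4$)
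then shows that the term also arises from $\TC_4$.
\end{itemize}
If the strong antineighbors of $u$ form one of the cliques, then $w$ is a
source or sink within the term, which is impossible. So we may assume that all
vertices of the term are core vertices. Its semiadjacent pairs then give
homogeneous pairs of $G$, which are skeletal. Hence it is a bead: monotone for
$\TC_2$, and of bounded clique-width otherwise.

Concatenate the blocks of the terms, reversing paths where necessary, and
place $V_0,V_1,V_2$ on the three thirds of $\mathbb Z_{3m}$. The worn chain
gives (N3) and (N4) between different terms. Monotone orders are found by
comparing neighborhoods.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
If $\alpha(G)\le2$, then (c) holds. If $V(G)$ is a union of three cliques, use
Lemma~\ref{threecliqued}. Otherwise apply Theorem~\ref{global}. Icosahedral
and circular interval thickenings are easy, and Lemma~\ref{stripcase} handles
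the partition.

For an antiprismatic thickening, $H_0$ is not $3$-colorable. By
Theorem~\ref{prism} and Lemma~\ref{pathcycle}, either (e) holds or ten
vertices meet all triangles of $H_0$. If one of them is in a semiadjacent
pair, replace it by the third vertex of its only triangle. This gives (c).
Outcomes (a)--(c) can be tested by standard algorithms and enumeration.
\end{proof}

\section{Coloring complements of necklaces}

Our aim in this section is the following.

\begin{theorem}\label{necklace}
Given a necklace $H$ and an integer $k$, one can find a $k$-coloring of
$\overline H$, if one exists, in deterministic polynomial time.
\end{theorem}

Throughout the section, $H$ is the complement of a connected
$(K_{1,3},4K_1)$-free graph. We use a simple balancing argument
(compare~\cite{dW}). Suppose that a partition of $H$ into $k$ cliques has a
triangle and a class with at most one vertex. As triangles are dominating, we
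can move a vertex from the former to the latter. So for $k\ge n/2$ the problem
is one of maximum matching. For $k<n/2$, we seek a \emph{solution}: a partition
of $V(H)$ into $t=n-2k$ triangles and $k-t$ edges, called \emph{pairs}.

\subsection{Fractional matchings}

\begin{lemma}\label{blossom}
Suppose that $H$ has a solution. If $\mathcal P$ is a packing of $t$ triangles
and $H\setminus V(\mathcal P)$ has a fractional perfect matching, then it has
a perfect matching.
\end{lemma}
\begin{proof}
Suppose not. By the Gallai--Edmonds theorem~\cite{LP}, there is a set $S$ such
that $H\setminus(V(\mathcal P)\cup S)$ has at least $|S|+2$ factor-critical
components. At most $|S|$ of them are single vertices. So two of them,
$R_1,R_2$, are not bipartite.

Let $U$ be the set of vertices complete to $R_1\cup R_2$. A common neighbor of
the ends of an edge of $R_1$ is complete to $R_2$, since triangles are
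dominating. It is therefore also complete to $R_1$, so it lies in $U$. The
same holds for edges of $R_2$. If $u\in U$ and $z$ is nonadjacent to $u$, then
$N(z)$ meets every edge of $R_1$. It therefore contains an edge of $R_1$, and
$z\in U$. Since $\overline H$ is connected, $U=\emptyset$. Thus no edge of
$R_1\cup R_2$ lies in a triangle.

Given a triangle $T$, color each vertex of $R_i$ by one of its neighbors in
$T$. This coloring is proper, so it uses all of $T$. Hence every core vertex
has neighbors in both $R_1$ and $R_2$, and so lies in $V(\mathcal P)\cup S$.
Deleting the triangles of a solution from $V(\mathcal P)\cup S$ leaves $|S|$
vertices. They violate Tutte's condition for the pairs of that solution.
\end{proof}

A \emph{selection problem} consists of a graph $F$, demands $\kappa(v)\ge0$,
and disjoint \emph{groups}. A group is a set of disjoint \emph{units}, made of
vertices of demand one, together with a \emph{quota}. Either all units of the
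group are single vertices, or they are the edges of an induced matching. In
the latter case, every outside vertex with a neighbor in the group must have a
neighbor in each unit.

A \emph{selection} $x$ assigns values in $[0,1]$ to the units, summing to the
quota in each group. Write $x(v)$ for the value of the unit containing $v$, or
$0$ if there is none. The problem is \emph{feasible} if, for some $x$, a
fractional matching gives each $v$ mass exactly $\kappa(v)-x(v)$. A function
$\varphi$ on $V(F)$ is \emph{admissible} if $\varphi(u)+\varphi(v)\le0$ for
every edge $uv$. Put
\[\Psi(\varphi)=\min_x\sum_v(\kappa(v)-x(v))\varphi(v).\]
The minimum is attained by selecting the units with the largest
$\varphi$-sums. Increasing $\varphi$ does not decrease $\Psi$. A
\emph{signing} is an admissible function with values in $\{-1,0,1\}$.

\begin{lemma}\label{signing}
A selection problem is feasible if and only if $\Psi(\varphi)\le0$ for every
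signing $\varphi$.
\end{lemma}
\begin{proof}
By linear programming duality, it is feasible exactly when
$\Psi(\varphi)\le0$ for all real admissible $\varphi$. Suppose that
$\Psi(\varphi)>0$. We modify $\varphi$ on each group of edges in turn.

Let $\rho$ be the largest value of $\varphi$ on an outside neighbor of the
group, attained at $w$. If $\rho\le0$, or there is no such neighbor, set
$\varphi=0$ on the group. Otherwise, in each unit give one neighbor of $w$ the
value $-\rho$, and give the other vertex the largest admissible value. No unit
sum decreases. Afterwards each unit of the group contains a vertex of one
common value.

For $\theta>0$, let $\varphi_\theta(v)$ be the sign of $\varphi(v)$ if
$|\varphi(v)|>\theta$, and $0$ otherwise. This is a signing. Within each group
its unit sums are a nondecreasing function of those of $\varphi$. So
$\Psi(\varphi)=\int_0^\infty\Psi(\varphi_\theta)\,d\theta$, and some
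$\Psi(\varphi_\theta)$ is positive.
\end{proof}

Suppose that the zeros of a signing $\varphi$ split into stable sets
$Z_1,Z_2$. Call the split \emph{coherent} if, in each group, all zeros in
one-vertex units or in edge units of sum $-1$ lie in the same $Z_i$. Define
$\varphi^\pm$ by assigning $\pm1$ to $Z_1$ and $\mp1$ to $Z_2$. These are
signings without zeros. For a coherent split, one ordering of the units sorts
their sums under all three functions, so
\begin{equation}\label{average}
2\Psi(\varphi)=\Psi(\varphi^+)+\Psi(\varphi^-).
\end{equation}

A signing is \emph{tidy} if each vertex of value $-1$ has a neighbor of value
$1$. Suppose that a group consists of blade edges of a fan. If a tidy signing
has units of sum $-1$ with zeros on both blades, then some vertex of value $1$
is mixed on a blade. That vertex is non-core.

In a necklace, a \emph{fractional solution} consists of a packing in the
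blocks other than fans, masses on the triangles of fans, and a fractional
matching. Together they cover each vertex exactly once. We require each fan to
have integer total mass, and the triangles to have total mass $t$.

\begin{lemma}\label{rado}
From a fractional solution, one can find in polynomial time a packing of $t$
triangles whose deletion leaves a graph with a fractional perfect matching.
\end{lemma}
\begin{proof}
Give demand zero to the vertices of the packing. For each fan, do the same for
as many vertices of its hub as the mass of the fan. All other demands are one.
The blade edges of the fans form the groups of a feasible selection problem on
$H$, and the total demand left after a selection is even.

Take a feasible $x$ and a unit $e$ with $x_e>0$. Give $e$ demand zero, remove
it from its group, and reduce the quota $\tau$ by one. We show that the new
problem is feasible. Repeating this step proves the lemma.

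Otherwise, some tidy signing has $\Psi'(\varphi)\ge1$ in the new problem. Let
$\sigma$ be the sum of $e$, and let $\lambda$ be the $\tau$th largest sum in
its group. Then $\Psi'(\varphi)=\Psi(\varphi)+(\lambda-\sigma)^+$, so
$\sigma<\lambda$. Hence $x$ does not attain $\Psi(\varphi)$, and
$\Psi(\varphi)\le-1$. This forces $\sigma=-2$, $\lambda=0$ and
$\Psi(\varphi)=-1$.

Some vertex $w$ of value $1$ has a neighbor in $e$, and hence in every unit of
the group. So a unit of sum zero has the form $vv'$, with $\varphi(v)=1$ and
$w$ adjacent to $v'$ but not to $v$. Let $p$ be a vertex of the hub. Then $w$
is nonadjacent to $p$.

Every zero is nonadjacent to $v$, so it is adjacent to $p$ or to $v'$. Let
$Z_1$ be the set of zeros adjacent to $p$, and let $Z_2$ be the rest. An edge
in $Z_1$ would form, with $p$, a triangle not dominating $w$. An edge in $Z_2$
would form a triangle containing $v'$ but not $v$. So both sets are stable.

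This split is coherent. Since $p$ is mixed on no blade, the only danger is a
fan with a different hub whose units of sum $-1$ have zeros on both blades.
Then $v$ is anticomplete to those blades. By (N3), $p$ is complete to one and
$v'$ to the other. Some non-core vertex of value $1$ is mixed on them, and so
has neighbors in both. It is adjacent to $p$ or $v'$, so it lies in a
triangle, a contradiction.

For $\varphi^\pm$ we still have $\sigma=-2$ and $\lambda=0$. So both values
$\Psi(\varphi^\pm)$ are negative. They are also even, and~\eqref{average}
gives $\Psi(\varphi)\le-2$, a contradiction.
\end{proof}

\subsection{Beads and double links}

The \emph{own sites} of a bead are its three sites, and those of a double link
are $M,X,M'$. No vertex outside the own sites is mixed on one of them. A
\emph{profile} specifies the number of triangles in each block, and the number
of vertices left uncovered in each own site. To \emph{realize} it is to give a
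packing and a matching within the own sites with these numbers. A profile
determines the number of matching edges between each two own sites.

\begin{lemma}\label{profile}
Given a realizable profile of a bead or double link, one can find in
polynomial time a realization in which the matching may be fractional.
\end{lemma}
\begin{proof}
Double links have bounded clique-width. For bounded clique-width, use the
standard dynamic program~\cite{KoRo}. It records how many partial classes
there are of each type, a type being a multiset of at most three labels.

Consider a monotone bead with sites $A_0,A_1,A_2$, and concatenate their
orders cyclically. Let the profile ask for $\tau$ triangles and $e_r$
uncovered vertices in $A_r$.

No stable set $\{a,b,c\}$ meets $A_0,A_1,A_2$ in this order. Indeed, let
$ab'c'$ be a triangle. Then $b'>b$, so $b$ is adjacent to $c'$. Hence $c'>c$,
and $c$ is adjacent to $a$. It follows that every stable set extends to a
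stable \emph{arc}: a suffix of $A_r$ together with a prefix of $A_{r+1}$.

A set $T$ with $\tau$ vertices in each site is a union of $\tau$ triangles if
and only if it has at most $\tau$ vertices in each stable arc. For
sufficiency, group the $i$th vertices of the three sites.

Add a set $E_r$ of $e_r$ new vertices, complete to $A_r$ and with no other
neighbors. We need the enlarged graph minus $T$ to have a fractional perfect
matching. Equivalently, every stable set $D$ must satisfy $|N(D)|\ge|D|$. For
$D\subseteq E_0\cup E_1\cup E_2$ this holds, since the profile is realizable.

Suppose that $D$ contains $v\in A_0$, say. The nonneighbors of $v$ split into
two stable sets. One consists of those before $v$ in $A_0$ and those in
$A_2\cup E_1$, and the other consists of the rest. So the vertices outside
$D\cup N(D)$ split into two stable sets. Adding each of these to $D$ shows
that it suffices for every stable set to contain at most half of the remaining
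vertices.

Thus all conditions on $T$ bound the number of its vertices in arcs. Since
$|T|=3\tau$, these are difference constraints on prefix counts, and an
integral solution can be found by shortest paths.
\end{proof}

\subsection{Proof of Theorem~\ref{necklace}}

We first put a solution into a normal form. We then show that polynomially
many guesses and a linear program recover enough of it. Assume that $H$ has a
solution and that $m\ge100$. For smaller $m$, declare every block fixed and
$\Sigma$ empty, in the terminology below, and go straight to the guesses.

The \emph{position} $p(v)$ of a core vertex is the index of a site containing
it. That of a non-core vertex is $j+2m$, with $j$ as in (N4).

\claim{1}{Adjacent vertices have positions at distance at least $m-2$. Two
vertices at distance at least $m+3$ are adjacent unless both are non-core.}
\begin{proof}[Proof of (1)]
Blocks at distance three or more share no site. So for core vertices this
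follows from (N3), whichever sites are chosen. For one non-core vertex it
follows from (N4). Adjacent non-core vertices have no common neighbor, so
their index sets $\{j+1,\dots,j+m-1\}$ are disjoint. This proves (1).
\end{proof}

Given an \emph{origin} $o$, write a position as $o+rm+h$, with \emph{track}
$r\in\mathbb Z_3$ and \emph{height} $0\le h<m$. Blocks are indexed by height.
A pair with an end of height in $[2,m-3]$ has its \emph{tail} on some track
$r$ and its \emph{head} on track $r+1$. By (1), the head is at most two lower
than the tail.

Choose a solution maximizing the sum of $d(3m-d)$ over its pairs, where $d$ is
the distance between the ends. This choice does not depend on the origin. A
paired vertex is of the \emph{first kind} if it is a core vertex, and of the
\emph{second kind} if its partner is. It may be of both kinds.

\claim{2}{Among the vertices of one kind on one track, with heights in
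$[2,m-3]$, no tail is five or more higher than a head.}
\begin{proof}[Proof of (2)]
Let $uv$ and $u'v'$ be pairs, tails first, where $v,u'$ violate the claim. Put
$\gamma=h(u')-h(v)\ge5$. By (1), $uu'$ and $vv'$ are edges, as each has a core
end. Using them instead increases the sum by
$2\gamma\,(m-h(v')+h(u))>0$. This proves (2).
\end{proof}

\emph{Mark} height zero. For each track and kind, also mark the least height
of a head in $[2,m-3]$, if there is one. An interval of blocks is \emph{clean}
if it is at distance at least five from all marks. It is \emph{two-way} if,
among the pairs with both ends at its heights, one has a core tail and one has
a core head.

\claim{3}{After changing the origin and adding at most seven marks, there is a
(possibly empty) interval $\Sigma_0\subseteq[5,m-5]$ that contains every clean
two-way interval and has the following property. At heights in $\Sigma_0$, all
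vertices of either kind on track $0$ are tails, and all those on track $1$ are
heads.}
\begin{proof}[Proof of (3)]
By (2), in a clean interval all vertices of one kind on one track have the
same role. Let a clean two-way interval have a core tail on track $r$. Its
partner is a head of the second kind on track $r+1$. The core head cannot be
on track $r$. It cannot be on track $r+2$ either, as its partner would be a
tail of the second kind on track $r+1$. So the interval has tails of both
kinds on track $r$ and heads of both kinds on track $r+1$. Call $r$ its
\emph{type}.

If all clean two-way intervals have one type, rename the tracks so that it is
$0$. By (2), the smallest interval containing them all is as required.

The mark for the first kind on track $r+1$ lies above all intervals of type
$r+1$ and below all those of type $r$. So the three types cannot all occur. If
types $r$ and $r+1$ both occur, move the origin to that mark. The intervals
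below it move to the top and their track numbers drop by one, so only type $r$
remains. Add the marks for the new origin, and use the previous case. This
proves (3).
\end{proof}

Let $h_0$ be the greatest height in $\Sigma_0$ of a paired core vertex on
track $0$. Let $h_1$ be the least such height on track $1$. Mark both, if they
exist. Every clean two-way interval now lies between $h_1$ and $h_0$.

Call a double link \emph{central} if its site $X$ is on track $2$. Let
$\Sigma$ be the interval $[h_1+30,h_0-30]$, or the empty interval if this is
undefined or has fewer than ten blocks. Extend $\Sigma$ by at most four blocks
at each end, so that it splits no double link and contains all blocks of the
hubs of its central double links. This is possible because two central double
links never share a hub.

A block outside $\Sigma$ is \emph{fixed} if it, or the other half of its
double link, is within distance $100$ of a mark. The remaining blocks outside
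$\Sigma$ form \emph{free intervals}. There are boundedly many fixed blocks and
free intervals. No free interval, even when enlarged by $90$ blocks at each
end, is two-way.

Let $A,B,C$ be the unions of the sites of $\Sigma$ on tracks $0,1,2$. Obtain
$H^+$ from $H$ by making the sites on tracks $0$ and $1$ of each bead in
$\Sigma$ complete to each other. Likewise make $M$ complete to $M'$ in each
central double link of $\Sigma$.

A blade in $A$ is \emph{loose} if its hub is in $B$, and a blade in $B$ is
loose if its hub is in $A$. For $a\in A$, let $a^*$ be the union of the sites
of $A$ up to and including that of $a$. If that site is loose, replace it by
$\{a\}$. For $b\in B$, define $b^*$ in the same way, using the sites from that
of $b$ upwards. Put $c^*=C$ for $c\in C$, and $v^*=\{v\}$ for all other $v$.

Let $F$ be the graph on $V(H)$ in which $uv$ is an edge when $u^*$ is complete
to $v^*$ in $H^+$. In $F$, all vertices of $C$ have the same neighbors, none
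of them in $A\cup B$. The vertices of any one site of $A\cup B$ that is not
loose also have the same neighbors.

A \emph{joint} is an edge of $H^+$ between $A$ and $B$ within one block of
$\Sigma$. Outside beads, every joint lies in a triangle, and its third vertex
is determined up to twins.

An \emph{upper pin} is an edge $av$ of $H$ in which $v$ is complete to $A$ and
$a$ lies in a site on track $0$ with height in $[\max\Sigma+20,m-3]$.
\emph{Lower pins} are defined symmetrically, reversing heights and exchanging
tracks $0$ and $1$. If $\Sigma$ is empty, then $F=H$ and we ignore pins.

\claim{4}{Every pair is an edge of $F$ or a joint outside the beads. Some pair
is an upper pin, and some pair is a lower pin.}
\begin{proof}[Proof of (4)]
The pairs defining $h_0$ and $h_1$ are pins, by (1) and (3). By (3), the
partner of a vertex of $C$ has height outside $\Sigma_0$. So it is complete to
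$C$, by (1).

By symmetry it remains to consider a pair $au$ with $a\in A$. By (3), $u$ is
on track $1$. If $u$ is non-core, then (N4) shows that it is complete to
$a^*$. Otherwise, choose blocks $i,l$ containing $a,u$, with $i\in\Sigma$, and
with $l\in\Sigma$ if $u\in B$.

If $l<i$, then by (N3) the site of $a$ or of $u$ is shared by these blocks. So
either $au$ is a joint outside the beads, or $l\notin\Sigma$ and $a^*$ is a
single hub. In the latter case $au\in E(F)$.

Let $l\ge i$, and suppose that $a'\in a^*$ and $u'\in u^*$ are nonadjacent in
$H^+$. They lie in blocks $i'\le i$ and $l'\ge l$. If $i'=l'$, this block is
not a bead, and $au$ is one of its joints. Otherwise, by (N3), blocks $i',l'$
share their site on track $2$. By the definition of $H^+$, this site is a hub.
It is common to blocks $i$ and $l$, so (N3) forces $i=l$. Again $au$ is a
joint outside the beads. This proves (4).
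\end{proof}

Consider a free interval, with the triangles of all other blocks held fixed.
The possible numbers of triangles in its blocks are described by upper bounds
on sums over single blocks, over the blocks of a hub, and over a double link.
For a double link, the three bounds due to its own sites are
\[\sum_q\min(|X_q|,|M_q|),\quad \sum_q\min(|X_q|,|M'_q|),\quad
\sum_q\min(|X_q|,|M_q|+|M'_q|).\]
All of these are difference constraints on prefix sums. So, for a given total,
there is a \emph{highest} count vector, minimizing all prefix sums, and a
\emph{lowest} one, maximizing them. Both can be computed, using
Lemma~\ref{profile} to find the capacities of beads.

\claim{5}{We may assume that each free interval has the highest or lowest
count vector for its total. Its triangles outside fans may be prescribed
arbitrarily, subject to these counts. Claim (4) still holds.}
\begin{proof}[Proof of (5)]
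Let $I$ be a free interval. By symmetry, no pair with both ends within $90$
blocks of $I$ has a core head. Let $v$ be a paired vertex in a site of $I$,
with partner $u$. If $u$ is more than five blocks from $I$, then by (1) it is
complete to the whole track of $v$ in $I$. Otherwise $u$ is a non-core head.
By (N4), it is then complete to all sites of $I$ on that track up to that of
$v$, except possibly the last if it is a blade. In both cases $u$ lies in no
site of $I$.

Take a new packing in $I$ with the highest count vector, nested with the old
one in each fan. The inequalities between prefix sums give a bijection from
new triangles to old ones that never increases the block. We may arrange that
each new triangle of a fan is mapped to itself or to a strictly lower block.

On each track this induces a bijection from the vertices covered by the new
packing to those covered by the old one. Iterate it from a paired vertex $v$
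that is now covered, until it reaches a vertex $v'$ that is not. The site of
$v'$ is no higher than that of $v$, and is strictly lower if $v$ is in a
blade. So $v'$ can replace $v$ in its pair. Distinct $v$ give distinct $v'$.
Moreover, $v$ and $v'$ have the same neighbors in $A\cup B\cup C$, so (4) is
preserved. This proves (5).
\end{proof}

The algorithm guesses the following:
\begin{itemize}
\item the origin, $\Sigma$, and the fixed blocks;
\item the number of triangles in each fixed block, and the profile of each
fixed bead and double link;
\item the total of each free interval, and whether it is highest or lowest;
\item the number $t_\Sigma$ of triangles in $\Sigma$, and the number $L$ of
these triangles plus pairs that are joints outside beads.
\end{itemize}
There are polynomially many choices, and we consider the correct one.

Use Lemma~\ref{profile} to realize the guessed profiles. Substitute the
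results into the solution, redistributing the pairs that leave each own site.
The pairs may now be fractional, but (4) still holds, with mass at least one
on pins of each type. The algorithm now knows all triangles outside $\Sigma$
that are not in fans, and the number of triangles in each fan outside
$\Sigma$.

For a bead $i\in\Sigma$ with sites $A_i,B_i,C_i$, let
$K_i=A_i\cup B_i\cup O_i$. Here $O_i$ is the set of vertices outside the bead
that are complete to $C_i$. Put $d_i=|K_i|-k$. Let $u_i$ be the largest $\tau$
such that the bead contains $\tau$ triangles and $(d_i-\tau)^+$ further
$A_i$--$B_i$ edges, all disjoint. Lemma~\ref{profile} gives $u_i$ and such a
family, since fractional matchings in bipartite graphs can be made integral.

Give demand zero to the vertices of the known triangles. Do the same for the
hub vertices needed by the fans outside $\Sigma$, and for $t_\Sigma$ further
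vertices of $C$. All other demands are one.

We set up a linear program with nonnegative variables $y$ on the edges of $F$,
$z$ on the joints, and $x$ on the blade edges of the fans outside $\Sigma$.
Let $\nu_i$ be the $z$-mass of block $i$. For a twin class $Q\subseteq C$
outside beads, let its \emph{load} be the $z$-mass of the joints complete to
$Q$. Let its \emph{capacity} be the number of its vertices not needed by
triangles outside $\Sigma$. The constraints are as follows.
\begin{enumerate}[(L1)]
\item Together, $x,y,z$ meet each demand exactly. The $x$-mass of each fan is
its known number of triangles, and $\sum_i\nu_i=L$.
\item The $y$-mass on upper pins is at least one, and likewise for lower pins.
\item Each bead of $\Sigma$ has $\nu_i\le u_i$. Each class $X_q$ of a central
double link of $\Sigma$ has load at least $|N_H(X_q)|-k$.
\item The \emph{profit}
$\sum_{\text{beads}}\nu_i+\sum_Q\min(\text{capacity}(Q),\text{load}(Q))$ is at
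least $t_\Sigma$.
\end{enumerate}
The profit is concave, so this is indeed a linear program.

\claim{6}{The linear program is feasible.}
\begin{proof}[Proof of (6)]
Use the solution. Put $z=1$ on the joint of each triangle in $\Sigma$, and on
each pair that is a joint outside beads. Up to permuting vertices with equal
neighborhoods in $F$, only (L3) needs checking.

Let $K=K_i$. Each triangle of the bead meets $K$ twice, and every other
triangle meets it once. The only edges inside $K$ join $A_i$ to $B_i$. Let $f$
be the mass of the pairs inside $K$ that are not counted by $z$. Let $g$ be
the mass of the pairs missing $K$. Counting $K$ over the $k$ classes gives
\begin{equation}\label{count}
|K|-k=\nu_i+f-g.
\end{equation}
So $f\ge d_i-\nu_i$, and hence $\nu_i\le u_i$.

For $K=N_H(X_q)$, the same identity holds with the load of $X_q$ in place of
$\nu_i$. Here $f=0$, because every edge of $H$ inside $K$ is a joint complete
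to $X_q$. So the load is at least $|K|-k$. This proves (6).
\end{proof}

Take any feasible point, and let $N_i$ be the prefix sums of $\nu$ along
$\Sigma$. For $\theta\in[0,1)$, let $\nu'$ have prefix sums
$N'_i=\lfloor N_i+\theta\rfloor$. If $\theta$ is uniform, then the sum over
each interval of blocks is rounded up or down, with the correct mean.

Within a double link we must also distribute $\nu'$ among the indices $q$.
Consider the $z$-masses for each index in each half, their sums over the two
halves, the totals of the two halves, and the grand total. These sums form two
laminar families. So our point is a convex combination of integer points that
round all of them up or down.

The possible values of the two half-totals, rounded together with their sum,
are affinely independent. Their distribution is therefore the same as under
random $\theta$. We can thus distribute $\nu'$ so that all these quantities
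are rounded with the correct mean.

This preserves (L3) and the bounds given by the sizes of the sites and twin
classes in $A\cup B$. It preserves the mean profit too, since each term is
linear between consecutive integers. (A fan with a blade in $C$ simply
contributes $\nu'_i$.) So some outcome has profit at least $t_\Sigma$. We find
one by trying the at most $m+1$ relevant values of $\theta$ and solving a flow
problem in each double link.

\claim{7}{For every $\theta$, the equations (L1) can be satisfied with block
totals $\nu'$.}
\begin{proof}[Proof of (7)]
Block totals $\nu$ define a selection problem on $F$. Each fan outside
$\Sigma$ is a group of edges. Each loose blade is a group of single vertices,
with quota $\nu_i$. Every other site of $A\cup B$ has its total demand reduced
by the totals of its blocks. Only the total matters there, as its vertices
have equal neighborhoods. Write $\Psi_\nu$ for the resulting function. The
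problem for $\nu$ is feasible, and we apply Lemma~\ref{signing} to $\nu'$.

Suppose that $\Psi_{\nu'}(\varphi)\ge1$. We may take the signing $\varphi$ to
be pointwise maximal. It is then tidy, and a vertex with a smaller
neighborhood has a value at least as large. By the definition of $F$, the
values of $\varphi$ are nondecreasing from site to site along $A$, and
nonincreasing along $B$. They are constant on the sites that are not loose.

The sum of the $s$ largest values on a site is concave in $s$. So there are
values $\alpha_i,\beta_i$ of $\varphi$, on the sites of block $i$ in $A$ and
$B$, such that
\[\Psi_{\nu'}(\varphi)\le\Psi_\nu(\varphi)+E,\qquad
E=\sum_i(\alpha_i+\beta_i)(\nu_i-\nu'_i).\]
The errors $N_i-N'_i$ lie in $[-\theta,1-\theta)$ and vanish at both ends of
$\Sigma$. Summation by parts gives $E<2$. It gives $E<1$ if $\varphi$ takes no
value $1$ on $A\cup B$.

If $\varphi$ has no zeros, then $\Psi_{\nu'}(\varphi)$ is even and less than
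two, a contradiction. Raising such a signing to a maximal one creates no
zeros. So $\Psi_{\nu'}\le0$ on all signings without zeros.

As $E\ge1$, we may assume by symmetry that $\varphi(v)=1$ for some $v\in A$.
Since $E<2$,
\[-1<\Psi_\nu(\varphi)\le\sum_{uu'\in E(F)}y_{uu'}(\varphi(u)+\varphi(u')).\]
By (L2), some upper pin $au$ has $\varphi(a)+\varphi(u)=0$. As $u$ is adjacent
to $v$ in $F$, we get $\varphi(a)=1$.

Let $h$ and $h'$ be the heights of $v$ and $a$, so that $h\le h'-18$. Measure
positions from the origin. By (1), every vertex with position in
$[m+h+3,\,2m+h'-3]$ is adjacent in $F$ to $v$ or $a$, and so has value $-1$.
Hence all other values occur in the two arcs
\[[h'-m-2,\;h'-10]\qquad\text{and}\qquad[h'-9,\;m+h+2].\]
Each arc has length less than $m-2$, so its vertices form a stable set of $F$.

The resulting split of the zeros is coherent. All vertices of a blade have the
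same position, so the only danger is a fan whose units of sum $-1$ have zeros
on both blades. Then some non-core vertex of value $1$ is mixed on those
blades, and its position is at distance $m$ from both. But the two arcs
together have length less than $2m$, so they cannot contain all three
positions.

Now~\eqref{average} gives $\Psi_{\nu'}(\varphi)\le0$, a contradiction. This
proves (7).
\end{proof}

\claim{8}{We can construct a fractional solution.}
\begin{proof}[Proof of (8)]
Solve the equations in (7). Using the equality of neighborhoods in $F$, choose
actual disjoint joints in every block of $\Sigma$ that has no loose blade. In
double links, follow the distribution found above. In a bead, take the joints
of $\nu'_i$ of the $u_i$ triangles found earlier.

The profit is at least $t_\Sigma$. So we can extend exactly $t_\Sigma$ units
of $z$-mass to triangles, an integer amount in each block, and regard the rest
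as pairs. The vertices of $C$ have equal neighborhoods in $F$, so $y$ can be
redistributed over what remains of $C$.

We now have a fractional solution, except that $y$ may use edges of
$H^+\setminus H$. We remove these one bead, or one class $X_q$, at a time. The
sets $K$ from (6) are met exactly once by every joint not counted in the
relevant total or load. So~\eqref{count} applies, and no joint counted by $z$
is disturbed below. A pair missing $K$ has no end in $C$, since every neighbor
of $C$ in $F$ lies in $K$.

For a bead $i$, we have $f=d_i-\nu'_i+g$. The family found with $u_i$ still
supplies $(d_i-\nu'_i)^+$ disjoint $A_i$--$B_i$ edges of $H$. Put that much of
$f$ on them. At most $g$ remains. Each end of a pair $uv$ missing $K_i$ is
complete to $A_i$ or to $B_i$. They are not complete to the same one, since
that would give a triangle that meets the bead without belonging to it. So we
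can exchange the remaining mass, together with equal mass on such pairs, for
edges from $u,v$ to $A_i,B_i$.

For a class $X_q$ of a central double link, (L3) and~\eqref{count} give
$f\le g$. The added edges between $M_q$ and $M'_q$ are counted in $f$. Let
$uv$ be a pair missing $N_H(X_q)$. Each of its ends is complete to $P$ or to
$M_q$, as triangles are dominating. They are not both complete to $P$: all
blocks of $P$ are in $\Sigma$, so $uv$ would have an end in $C$. They are not
both complete to $M_q$, because every triangle meeting $M_q$ meets $X_q$.

So one end is complete to $M_q$. Similarly, one end is complete to $M'_q$.
These are different ends, because the common neighbors of $M_q$ and $M'_q$ lie
in $X_q\subseteq C$. The same exchange therefore removes all mass between
$M_q$ and $M'_q$.

These exchanges create only edges of $H$, and none with an end in $C$. So they
can be carried out successively. This proves (8).
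\end{proof}

Lemma~\ref{rado} now gives a packing of $t$ triangles. By
Lemma~\ref{blossom}, the rest of $H$ has a perfect matching, and we have found
a solution. The algorithm tries every guess and checks its output, so
incorrect guesses do no harm. This proves Theorem~\ref{necklace}.\qed

\section{Algorithms}

The coloring algorithm has three stages.

\begin{framed}
\noindent 1. Split along $1$-joins, make the graph skeletal, and replace
reducible strips by smaller graphs, for as long as possible.

\noindent 2. Color optimally each remaining graph that is not a line graph.

\noindent 3. Edge-color the multigraphs underlying the line graphs, and undo
the first stage.
\end{framed}

\subsection{Reduction to edge-coloring}

\begin{lemma}\label{ten}
If $\alpha(G)\le3$, $G$ is claw-free, and ten twin classes together meet every
triad, then $G$ can be colored optimally in randomized polynomial time.
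\end{lemma}
\begin{proof}
By the balancing argument, it suffices to find a solution in $\overline G$.
Let the classes be $L_1,\dots,L_{10}$. Guess the number $t_i$ of triangles
assigned to $L_i$, and delete $t_i$ of its vertices. Give all remaining edges
weight zero. For each edge complete to $L_i$, add a parallel copy of weight
$(n+1)^i$.

We need a perfect matching of weight exactly $\sum_it_i(n+1)^i$. As the
weights are polynomially bounded, this is an instance of Exact Matching. It
can be solved in randomized polynomial time with one-sided error~\cite{MVV}.
\end{proof}

\begin{lemma}\label{replace}
Let $(J,K,K')$ be a $k$-reducible strip of a claw-free graph $G$, with $G[J]$
$k$-colorable. In polynomial time one can construct a claw-free graph $G'$
with fewer vertices, such that:
\begin{itemize}
\item if $G$ is $k$-colorable, then so is $G'$;
\item for $q\ge k$, every $q$-coloring of $G'$ yields a $q$-coloring of $G$;
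\item every hole of $G'$ is no longer than some hole of $G$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $[l,u]$ be the interval of overlaps. Delete $J$. Add $l$ vertices to both
$K$ and $K'$, another $a-l$ to $K$ only, and another $b-l$ to $K'$ only. Join
$a-u$ of the vertices of the second group to all those of the third. As the
interior is nonempty, the number of vertices drops.

In $G'$, the neighborhood of every vertex of the two enlarged cliques is a
union of two cliques. For an old vertex of $K\setminus K'$, this is because
its neighbors outside $K$ are anticomplete to $X$, and so form a clique. The
case of $K'\setminus K$ is symmetric, and the others are immediate. All other
neighborhoods are unchanged, so $G'$ is claw-free.

The $a$ new vertices of $K$ and the $b$ new vertices of $K'$ can receive two
given color sets of sizes $a,b$ exactly when those sets have between $l$ and
$u$ common colors. So a $k$-coloring of $G$ gives one of $G'$. Conversely,
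given a $q$-coloring of $G'$, take a $k$-coloring of $G[J]$ with the same
overlap from a test graph, and rename its colors.

Finally, a hole through new vertices passes from $K$ to $K'$ through one or
two of them. Rerouting it along a shortest $X$--$Y$ path in $G[J]$ gives a
hole of $G$ that is at least as long.
\end{proof}

\begin{theorem}\label{reduction}
There is a randomized polynomial-time algorithm that, given a claw-free graph
$G$ and an integer $k\le n$, either fails or outputs multigraphs
$M_1,\dots,M_r$, with the following properties.
\begin{enumerate}[(i)]
\item If $G$ is $k$-colorable, then it fails with probability at most
$2^{-n}$, and every $M_i$ is $k$-edge-colorable.
\item For $q\ge k$, $q$-edge-colorings of $M_1,\dots,M_r$ yield a $q$-coloring
of $G$ in polynomial time.
\item If $\ell\ge4$ and $G$ has no hole longer than $\ell$, then no $M_i$ has
a cycle longer than $\ell$.
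\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem~\ref{skeletal}. Suppose that the resulting graph has a $1$-join.
Its clique is empty or has the form $N[x]\cap N[x']$ for an edge $xx'$, so it
can be found. Fail if this clique has more than $k$ vertices. Otherwise treat
the two sides separately. Their $q$-colorings can be combined by permuting
colors on one side.

If there is no $1$-join, apply Theorem~\ref{decomp}. In case (a), output the
multigraph. In cases (b), (c) and (e), find a $k$-coloring or fail, using the
algorithms for easy graphs, Lemma~\ref{ten} and Theorem~\ref{necklace},
respectively. In case (d), fail if $G[J]$ is not $k$-colorable. Otherwise
apply Lemma~\ref{replace} and start again.

Every round either ends, removes vertices, or splits the vertex set into two
disjoint parts. So there are $O(n)$ rounds. Repeating the randomized steps
gives the stated probability. This proves (i) and (ii).

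For (iii), a hole of length at least five has at most one vertex in each
clique of a homogeneous pair. A nonskeletal pair has a nonedge between its two
cliques. So the deletions in Theorem~\ref{skeletal} create no new hole length
above four. By Lemma~\ref{replace}, the other steps do not increase the
maximum hole length. Finally, a cycle of length at least four in $M_i$ gives a
hole of the same length in its line graph.
\end{proof}

\subsection{Coloring with $\chi+1$ colors}

\begin{theorem}[\cite{CHYZ}; see also~\cite{CJZ}]\label{GS}
In polynomial time, every multigraph $M$ can be edge-colored with at most
$\max\{\Delta(M)+1,\lceil\chi'_f(M)\rceil\}\le\chi'(M)+1$ colors, where
$\chi'$ and $\chi'_f$ are the chromatic index and fractional chromatic index.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
For each $k\le n$, run Theorem~\ref{reduction}, edge-color the multigraphs by
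Theorem~\ref{GS}, and convert the result to a coloring of $G$. Return the best
coloring found, or the trivial coloring if every run fails. For $k=\chi(G)$,
the run succeeds with probability at least $1-2^{-n}$, and each $M_i$ then
receives at most $k+1$ colors. By Theorem~\ref{reduction}(ii), so does $G$.
\end{proof}

\subsection{Optimal coloring when holes are short}

\begin{proof}[Proof of Theorem~\ref{holes}]
We may assume that $\ell\ge4$. By Theorem~\ref{reduction}(iii), the
multigraphs $M_i$ have no cycle longer than $\ell$, and so they have treewidth
at most $\ell$. Their $k$-edge-colorability can be decided by dynamic
programming over a tree decomposition. For each subset of a bag, record how
many colors have been used at exactly the vertices of that subset. There are
at most $(k+1)^{2^{\ell+1}}$ such records, which is polynomial since $k\le n$.
Now apply Theorem~\ref{reduction} with $q=k$ for each $k$, and return the best
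coloring found.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BOR} J.~Bartholdi, J.~Orlin, H.~Ratliff. Cyclic scheduling via
integer programs with circular ones. \emph{Oper. Res.} 28 (1980).
\bibitem{CHYZ} G.~Chen, Y.~Hao, X.~Yu, W.~Zang. A short proof of the
Goldberg--Seymour conjecture. arXiv:2407.09403.
\bibitem{CJZ} G.~Chen, G.~Jing, W.~Zang. Proof of the Goldberg--Seymour
conjecture on edge-colorings of multigraphs. arXiv:1901.10316.
\bibitem{CS1} M.~Chudnovsky, P.~Seymour. Claw-free graphs. I. Orientable
prismatic graphs. \emph{J. Combin. Theory Ser. B} 97 (2007), 867--903.
\bibitem{CS5} M.~Chudnovsky, P.~Seymour. Claw-free graphs. V. Global
structure. \emph{J. Combin. Theory Ser. B} 98 (2008), 1373--1410.
\bibitem{CS6} M.~Chudnovsky, P.~Seymour. Claw-free graphs. VI. Colouring.
\emph{J. Combin. Theory Ser. B} 100 (2010).
\bibitem{DHH} X.~Deng, P.~Hell, J.~Huang. Linear-time representation
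algorithms for proper circular-arc graphs and proper interval graphs.
\emph{SIAM J. Comput.} 25 (1996).
\bibitem{FOS} Y.~Faenza, G.~Oriolo, G.~Stauffer. Solving the weighted stable
set problem in claw-free graphs via decomposition. \emph{J. ACM} 61 (2014).
\bibitem{Goel} D.~Goel. Deterministic Exact Matching in subexponential time.
arXiv:2612.04427.
\bibitem{Holyer} I.~Holyer. The NP-completeness of edge-coloring.
\emph{SIAM J. Comput.} 10 (1981).
\bibitem{KRasy} A.~King, B.~Reed. Asymptotics of the chromatic number for
quasi-line graphs. \emph{J. Graph Theory} 73 (2013).
\bibitem{KR} A.~King, B.~Reed. Claw-free graphs, skeletal graphs, and a
stronger conjecture on $\omega$, $\Delta$, and $\chi$. arXiv:1212.3036.
\bibitem{KoRo} D.~Kobler, U.~Rotics. Edge dominating set and colorings on
graphs with fixed clique-width. \emph{Discrete Appl. Math.} 126 (2003).
\bibitem{LP} L.~Lov\'asz, M.~Plummer. \emph{Matching Theory}. North-Holland,
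1986.
\bibitem{LM} V.~Lozin, D.~Malyshev. Vertex coloring of graphs with few
obstructions. \emph{Discrete Appl. Math.} 216 (2017).
\bibitem{MVV} K.~Mulmuley, U.~Vazirani, V.~Vazirani. Matching is as easy as
matrix inversion. \emph{Combinatorica} 7 (1987).
\bibitem{NK} T.~Niessen, J.~Kind. The round-up property of the fractional
chromatic number for proper circular arc graphs. \emph{J. Graph Theory} 33
(2000).
\bibitem{OS} S.~Oum, P.~Seymour. Approximating clique-width and branch-width.
\emph{J. Combin. Theory Ser. B} 96 (2006).
\bibitem{PRT} M.~Preissmann, C.~Robin, N.~Trotignon. On the complexity of
colouring antiprismatic graphs. arXiv:1910.11001.
\bibitem{RR} C.~Robin, E.~Robinson. Coloring bridge-free antiprismatic graphs.
arXiv:2408.01328.
\bibitem{SH} W.-K.~Shih, W.-L.~Hsu. An $O(n^{1.5})$ algorithm to color proper
circular arcs. \emph{Discrete Appl. Math.} 25 (1989).
\bibitem{dW} D.~de Werra. Restricted coloring models for timetabling.
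\emph{Discrete Math.} 165/166 (1997).
\end{thebibliography}

\end{document}
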